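\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\thesubsection) #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\HC}{\mathit{HC}}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\THH}{\mathit{THH}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\rk}{\operatorname{rank}}

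\title{The Kaledin class and the Jordan form of categorical monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every smooth and proper $\bZ/2$-graded dg category over $\bC$, we prove that the Jordan type of the monodromy on periodic cyclic homology is dominated by that of the Kaledin class acting on Hochschild homology. This is the noncommutative version of Scherk's conjecture in singularity theory.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
An isolated hypersurface singularity $f$ determines two nilpotent operators, on spaces of the same dimension. One is the logarithm $N$ of the unipotent part of the monodromy. The other is multiplication by $f$ on the Jacobian ring. Scherk \cite{scherk} showed that $N^k$ vanishes whenever $f^k$ does. The stronger statement known as Scherk's conjecture,
\begin{equation} \label{eq:classical}
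\rk(N^k) \leq \rk(f^k) \quad \text{for all } k,
\end{equation}
constrains all the Jordan blocks rather than only the largest one. Varchenko \cite{varchenko} derived it from the mixed Hodge structure on vanishing cohomology.

Both operators make sense for any smooth and proper $\bZ/2$-graded dg category. Periodic cyclic homology carries a connection over the formal punctured disc \cite{kkp}, and the role of $f$ is taken by a Hochschild cohomology class $\kappa$. Chen recently proved that the connection is regular singular, with quasi-unipotent monodromy, and that $\kappa^k = 0$ implies $N^k = 0$ \cite[Theorems 1.2 and 1.8]{chen}. He also asked for a categorical counterpart of Scherk's conjecture, and proposed one for Calabi-Yau categories whose Hodge-to-de Rham spectral sequence degenerates \cite[Conjecture 6.9]{chen}. Pomerleano-Seidel had obtained a counterpart for the quantum connection of monotone symplectic manifolds \cite[Theorem 1.4]{ps}. Here we prove the categorical version of \eqref{eq:classical}, assuming neither the Calabi-Yau property nor degeneration.

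We take the language of Kaledin classes and pre-connections from Seidel's work on Lefschetz pencils \cite{seidel}. There, the dependence of an $A_\infty$-algebra on a parameter is controlled through its Kaledin class. That class vanishes, and integrating the resulting connection leads to a model over a finitely generated ring, where (given convergence) the formal parameter can take actual values. Our argument resembles this scheme, but the Kaledin class can be nonzero. Rescaling the differential produces a family with Kaledin class $\kappa$. We integrate its Gauss-Manin connection to a $q$-difference operator, show that this operator has coefficients in a finitely generated ring, and then set $q$ equal to a root of unity. At that value, the operator can be compared with $\kappa$ on one hand and with $N$ on the other. The ring of definition comes from homotopy theory, which does not figure in \cite{seidel}: we lift the family to complex $K$-theory and use the cyclotomic Frobenius.

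\subsection{Setup}
By Morita invariance it is enough to consider algebras \cite[Lemma 1.3]{chen}. Let $\cA$ be a smooth and proper $\bZ/2$-graded dg algebra over $\bC$. Its differential $d$ is a Hochschild cocycle, and we call
\begin{equation}
\kappa = [d] \in \HH^{\mathit{even}}(\cA)
\end{equation}
the Kaledin class. It acts on $\HH_i(\cA)$, $i \in \bZ/2$, by cap product.

Negative and periodic cyclic homology are computed from the normalized Hochschild complex, with differential $b+uB$, using power series and Laurent series in $u$ respectively. A Hochschild cochain $D$ has a Lie derivative $L_D$ and a contraction operator $\iota_D = e_D + uE_D$, where $e_D$ is the cap product \cite{getzler}. We use the signs from \cite[Section 2.3]{chen}. The connection on $\HP_*(\cA)$ is
\begin{equation} \label{eq:u-connection}
\nabla_{u\partial_u} = u\partial_u - \frac{\ell}{2} + \frac{\iota_d}{2u},
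\end{equation}
where $\ell$ multiplies $a_0 \otimes \cdots \otimes a_n$ by $n$. We use the following result.

\begin{theorem}[{Chen \cite[Theorem 1.2]{chen}}] \label{th:chen}
The connection \eqref{eq:u-connection} has a regular singularity at $u=0$, and the eigenvalues of its monodromy are roots of unity.
\end{theorem}

\subsection{The rank inequality}
Let $N$ be the logarithm of the unipotent part of that monodromy, and $N_i$ its part in parity $i$.

\begin{theorem} \label{th:main}
For $i \in \bZ/2$ and every $k \geq 1$,
\begin{equation} \label{eq:main}
\rk(N_i^k) \leq \rk\big(\kappa^k: \HH_i(\cA) \longrightarrow \HH_i(\cA)\big).
\end{equation}
\end{theorem}

\begin{scholium} \label{th:scholium}
Here is the linear algebra behind the statement. By Theorem \ref{th:chen}, $\HP_i(\cA)$ has a basis in which
\begin{equation} \label{eq:residue}
\nabla_{u\partial_u} = u\partial_u + \rho + O(u), \qquad \rho = \rho_{ss} + \rho_{n}.
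\end{equation}
Here $\rho$ is in Jordan normal form, and its diagonal part $\rho_{ss}$ has entries in $\bQ \cap [0,1)$. The monodromy is $\exp(-2\pi \sqrt{-1}\, \rho)$, so $N_i$ is conjugate to $\rho_n$. If the connection is defined over $K((u))$ for a subfield $K \subset \bC$, such a basis exists over $K((u))$. Indeed, Fuchs' criterion for regularity is independent of the field of constants, and since the exponents are rational, the shearing transformations can be carried out over $K$.

As an auxiliary step, we will see that $\kappa$ acts nilpotently and that $\HP_i(\cA)$ and $\HH_i(\cA)$ have the same dimension. The two sets of Jordan block sizes are then partitions of the same number, and \eqref{eq:main} says that the first is below the second in the dominance order.
\end{scholium}

\begin{corollary} \label{th:cy}
Suppose that $\cA$ is Calabi-Yau. Then the Jordan type of the monodromy is dominated by that of multiplication by $\kappa$ on $\HH^*(\cA)$. In particular, the monodromy has at least $\dim\, \HH^*(\cA)/(\kappa)$ Jordan blocks.
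\end{corollary}

This follows because a Calabi-Yau structure makes $\HH_*(\cA)$ a free $\HH^*(\cA)$-module of rank one. For general $\cA$, Theorem \ref{th:main} also sharpens Chen's bound on the largest block. To conclude that $N^k = 0$, it is enough for $\kappa^k$ to act trivially on Hochschild homology, even if it is nonzero as a cohomology class.

\subsection{Examples}
For matrix factorizations of an isolated singularity $f$, Hochschild homology is the Jacobian ring \cite{dyckerhoff}, and $\kappa$ acts as a nonzero multiple of $f$. Up to a twist by a power of $u^{1/2}$, \eqref{eq:u-connection} is the Fourier-Laplace transform of the Gauss-Manin connection \cite{shklyarov}. We therefore recover \eqref{eq:classical} without using Hodge theory.

For instance, take
\begin{equation}
f = x_1^a + x_2^b + x_3^c + x_1x_2x_3 + x_4^{m+1}, \qquad 1/a+1/b+1/c<1.
\end{equation}
The Milnor number is $m(a+b+c-1)$. Multiplication by $f$ has square zero and rank $m$. A bound on the largest block only gives $N^2 = 0$, whereas \eqref{eq:main} gives $\rk(N) \leq m$, which is the true value. The inequality can also be strict. The singularity $x_1^5+x_2^5+x_1^3x_2^3$ has monodromy of finite order, but $f$ is nonzero in its Jacobian ring.

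\begin{remark}
Varchenko's theorem accounts for this discrepancy: $N$ is conjugate to the map induced by $f$ on the associated graded of the $V$-filtration. We do not prove a categorical version of that refinement.
\end{remark}

\subsection{Structural properties}
Theorem \ref{th:main} is a consequence of an arithmetic statement. By Lemma \ref{th:descent} below, $\cA$ is Morita equivalent to a smooth and proper algebra defined over a finitely generated field $K \subset \bC$. From now on we work over $K$. Introduce the family
\begin{equation} \label{eq:family}
\cA_s = (\cA[s^{\pm 1}],\, s\,d),
\end{equation}
with unchanged product, and write $\theta = s\partial_s$. The negative cyclic homology $H_K$ of \eqref{eq:family}, relative to $K[s^{\pm 1}]$, is a module over $R_K = K[s^{\pm 1}][[u]]$. It carries the Getzler-Gauss-Manin operator
\begin{equation} \label{eq:ggm}
u\nabla_\theta = u\theta - \iota_{sd}.
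\end{equation}
Set $q = e^u$. For a subring $O \subset K$ and a prime $p$, define
\begin{equation} \label{eq:rings}
\begin{aligned}
& R = O[s^{\pm 1}][[q-1]] \subset R_K, \\
& R_p = R/(1+q+\cdots+q^{p-1}), \\
& D_p = R_p[(q-1)^{-1}].
\end{aligned}
\end{equation}
An endomorphism of a finite free module is said to have rank $\leq r$ if its minors of size $r+1$ vanish. This condition is independent of the basis. It is preserved by base change, and by composition with other endomorphisms. Let $r_{i,k}$ be the right hand side of \eqref{eq:main}.

\begin{theorem} \label{th:structure}
(i) $H_K$ is a free $R_K$-module, with $H_K/uH_K = \HH_*(\cA_s)$. The operator $u\nabla_\theta$ is nilpotent modulo $u$. Hence $z = \exp(u\nabla_\theta)$ is defined, and satisfies $zs = qsz$.

(ii) There are a finitely generated subring $O \subset K$ and a homogeneous basis of $H_K$, whose $R$-span $H$ is preserved by $z$, with the following property. For every prime $p$, the $D_p$-linear endomorphism $(z^p-1)^k$ of $H_i \otimes_R D_p$ has rank $\leq r_{i,k}$.
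\end{theorem}

\begin{remark}
The operator $z^p$ is a curvature in the sense of Di Vizio \cite{divizio}, and the way we use it is modelled on the use of $p$-curvature in \cite{katz, ps}. Relations between $p$-curvature and the Kodaira-Spencer class were established in \cite{pvv, rezchikov} for $\bZ$-graded families, and in \cite{chen} for \eqref{eq:u-connection}. The use of spectral lifts and of the cyclotomic Frobenius goes back to Kaledin's degeneration theorem and its later proofs \cite{kaledin, mathew, kkm}; Lemma \ref{th:cartier} follows \cite{mathew} closely. That $K$-theory coefficients produce $q$-deformations is known from $q$-de Rham cohomology, see e.g.\ \cite{wagner}. The interpretation of a connection as an equivariant parameter is familiar from gauge theory \cite{teleman}.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:argument} deduces Theorem \ref{th:main} from Theorem \ref{th:structure} by elementary algebra. The other sections prove Theorem \ref{th:structure}. Section \ref{sec:k} lifts the family to $K$-theory and defines $z$ topologically. Section \ref{sec:frobenius} computes it at roots of unity. Section \ref{sec:connections} identifies its logarithm with \eqref{eq:ggm}.

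\section{The argument\label{sec:argument}}

We begin with the part of the proof that is closest to the monodromy. Theorem \ref{th:structure} is assumed in this section, except in Lemma \ref{th:rescale}.

\subsection{Rescaling the differential}
View $\cA$ as a $\bZ$-graded dg algebra over $K[\beta^{\pm 1}]$, with $\beta$ of homological degree $2$. Multiplying the degree $n$ part by $s^n$ identifies $\cA_s$ with the pullback of the constant family along an automorphism $\beta \mapsto s^{\pm 2}\beta$ of $K[s^{\pm 1},\beta^{\pm 1}]$. Hence $\cA_s$ is smooth and proper over that ring.

In the next statement, the cyclic variable for $\cA$ itself is called $w$.

\begin{lemma} \label{th:rescale}
There is an isomorphism
\begin{equation} \label{eq:pullback}
H_K \cong \HC^-_*(\cA) \otimes_{K[[w]]} R_K, \qquad w \mapsto u/s^2,
\end{equation}
under which $\nabla_\theta(v \otimes 1) = -2\,(\nabla_{w\partial_w} v) \otimes 1$. Similarly $\HH_*(\cA_s) \cong \HH_*(\cA)[s^{\pm 1}]$, and the operator induced by \eqref{eq:ggm} on that space is $-s^2\kappa$.
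\end{lemma}

\begin{proof}
Write $b = b_1+b_2$, where the two terms come from the differential and the product. The operator $b_1$ preserves length, $b_2$ and $e_d$ lower it by one, and $B$ and $E_d$ raise it by one. Therefore
\begin{equation}
\begin{aligned}
& s^{-\ell}(sb_1 + b_2 + uB)s^{\ell} = s(b+wB), \\
& s^{-\ell}(\theta - u^{-1}\iota_{sd})s^{\ell} = \theta + \ell - w^{-1}(e_d + wE_d).
\end{aligned}
\end{equation}
On series in $w$ we have $\theta = -2w\partial_w$, which gives both formulae on the chain level. By homological perturbation, the negative cyclic complex of $\cA$ is homotopy equivalent to a finite rank free complex over $K[[w]]$. Since $R_K$ is flat over $K[[w]]$, we get \eqref{eq:pullback}.
\end{proof}

\subsection{An integral lattice}
Fix a parity $i$, and restrict all modules to that parity. Let $h = \dim \HH_i(\cA)$. By Theorem \ref{th:structure}(i) and Lemma \ref{th:rescale}, this is also the dimension of $\HP_i(\cA)$. Note that Theorem \ref{th:structure}(ii) remains true if we adjoin finitely many elements of $K$ to $O$. The operator $z$ is semilinear for the automorphism $\sigma$ of $R$ given by $s \mapsto qs$. Set
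\begin{equation}
\delta = (z-1)/(q-1).
\end{equation}

\begin{lemma} \label{th:lattice}
After enlarging $O$, there is a basis of $H[(q-1)^{-1}]$ whose $R$-span $L$ is preserved by $\delta$, and such that $\delta$ acts on $L/(q-1)L = O[s^{\pm 1}]^h$ by $\theta - 2\rho$.
\end{lemma}

\begin{proof}
Take a basis as in \eqref{eq:residue}, and use \eqref{eq:pullback} to turn it into a basis of $H_K[u^{-1}]$. Its $R_K$-span $L_K$ is preserved by $\nabla_\theta$, which acts on $L_K/uL_K$ by $\theta-2\rho$. On $L_K$ we have $z \equiv 1 + u\nabla_\theta$ modulo $u^2$. So $\delta$ preserves $L_K$, and has the same reduction $\theta - 2\rho$.

Let $P \in \mathit{GL}_h(R_K[u^{-1}])$ express this basis in terms of a basis of $H$. Truncate the $(q-1)$-expansion of $P$ at a high enough order that the resulting $P'$ satisfies $P^{-1}P' \equiv 1$ modulo $q-1$. Then $P'$ defines another basis $(g_j)$ of $L_K$, with the same reduction. The matrix $P'$ involves only finitely many elements of $K$. The leading coefficient of $\det(P')$ is a unit of $K[s^{\pm 1}]$, hence of the form $cs^m$. Adjoin those finitely many elements and $c^{-1}$ to $O$. Then $P' \in \mathit{GL}_h(R[(q-1)^{-1}])$.

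The coefficients of $\delta g_j$ in the basis $(g_j)$ now lie in $R[(q-1)^{-1}] \cap R_K = R$. Finally, for $a \in R$,
\begin{equation}
\delta(a g_j) = \sigma(a)\, \delta g_j + \frac{\sigma(a)-a}{q-1}\, g_j,
\end{equation}
and the fraction lies in $R$. Hence $\delta$ preserves the $R$-span of the $g_j$.
\end{proof}

\subsection{Specializing to a root of unity}
Since $O$ is a finitely generated ring of characteristic zero, only finitely many primes are invertible in it. Choose $p > \max(h,2)$ which is not invertible. The entries of $\rho$ are rational and lie in $O$, so they can be reduced modulo $p$.

Write $\varpi$ for the image of $q-1$ in $R_p$. Because $1+q+\cdots+q^{p-1}$ reduces to the nonzero element $p$ of the domain $R/(q-1)$, the element $\varpi$ is not a zero divisor. So
\begin{equation} \label{eq:inclusion}
R_p \subset D_p, \qquad R_p/\varpi = (O/p)[s^{\pm 1}] \neq 0.
\end{equation}
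The defining relation of $R_p$ reads $\sum_{j=1}^p \binom{p}{j}\varpi^{j-1} = 0$, and gives
\begin{equation} \label{eq:p}
p \equiv -\varpi^{p-1} \mod \varpi^p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
On $L \otimes_R R_p$ we have $z = 1+\varpi\delta$, where $\delta$ commutes with $\varpi$. By \eqref{eq:p},
\begin{equation}
z^p - 1 = \sum_{j=1}^p \binom{p}{j} \varpi^j\delta^j \equiv \varpi^p(\delta^p-\delta) \mod \varpi^{p+1}.
\end{equation}
Hence $\Psi = \varpi^{-p}(z^p-1)$ is an endomorphism of $L \otimes_R R_p$. It is $R_p$-linear, since $\sigma^p = 1$ on that ring. We have $L \otimes_R D_p = H \otimes_R D_p$. Therefore, Theorem \ref{th:structure}(ii) and \eqref{eq:inclusion} show that $\Psi^k$ has rank $\leq r_{i,k}$.

Now reduce modulo $\varpi$. The operators $\theta$, $\rho_{ss}$, $\rho_n$ commute. In characteristic $p$, they satisfy $\theta^p = \theta$, $\rho_{ss}^p = \rho_{ss}$ and $\rho_n^p = 0$. By Lemma \ref{th:lattice}, the reduction of $\Psi$ is
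\begin{equation}
(\theta-2\rho)^p - (\theta-2\rho) = 2\rho_n.
\end{equation}
It follows that $\rho_n^k$ has rank $\leq r_{i,k}$ over the nonzero ring $R_p/\varpi$. Since $\rho_n$ is a nilpotent matrix in Jordan form, the ranks of its powers are the same over every nonzero ring. This proves \eqref{eq:main}.
\end{proof}

\section{Families over complex $K$-theory\label{sec:k}}

This section constructs the objects that appear in Theorem \ref{th:structure}(ii). For an $E_\infty$-ring $A$, an $A$-linear category will mean a small idempotent-complete stable $\infty$-category tensored over perfect $A$-modules. Such a category is smooth and proper exactly when it is dualizable. The circle which acts on Hochschild homology is denoted by $T$.

\subsection{Choosing a lift}
The following is due to To\"en \cite{toen} for ordinary rings; see \cite{kkm} for ring spectra.

\begin{lemma} \label{th:descent}
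Let $A$ be a filtered colimit of $E_\infty$-rings $A_j$. Every smooth and proper $A$-linear category is the base change of a smooth and proper $A_j$-linear category, for some $j$.
\end{lemma}

We recall the reason, to make it clear that connectivity plays no role. Linear categories form a compactly generated $\infty$-category, whose compact objects include the unit and are closed under tensor product. The compact objects over $A$ form the colimit of those over the $A_j$. A dualizable object and its dual are compact. A duality between them consists of two maps and two homotopies, and these all descend to some $A_j$.

Choose a transcendence basis $x_1,\dots,x_m$ of $K$, and a subring $O \subset K$ with fraction field $K$ which is \'etale over $\bZ[x_1,\dots,x_m]$. \'Etale extensions of $\pi_0$ lift uniquely to $E_\infty$-rings \cite[Theorem 7.5.0.6]{lurie}. Applying this to $\KU \otimes \Sigma^\infty_+\mathbb N^m$ gives an $E_\infty$-$\KU$-algebra $\Lambda$ with
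\begin{equation}
\pi_*\Lambda = O[\beta^{\pm 1}].
\end{equation}
Let $\Lambda_K$ be obtained by inverting all nonzero elements of $O$. Since $\KU \otimes \bQ \simeq \bQ[\beta^{\pm 1}]$, the same uniqueness result shows that $\Lambda_K \simeq K[\beta^{\pm 1}]$. Set
\begin{equation}
A = \Lambda \otimes \Sigma^\infty_+\bZ = \Lambda[s^{\pm 1}], \qquad A_K = \Lambda_K[s^{\pm 1}].
\end{equation}

\begin{setup} \label{th:setup}
After inverting an element of $O$, we choose a smooth and proper $A$-linear category $\cC$, whose base change to $A_K$ is the category of perfect $\cA_s$-modules. Write
\begin{equation}
M = \HH(\cC/\Lambda), \qquad X = \HH(\cC/A), \qquad H = \pi_*(X^{hT}).
\end{equation}
We require $\pi_*X$ to be a free $\pi_*A$-module. Fix a basis $(e_j)$, with elements in degrees $0$ and $1$.
\end{setup}

Such a $\cC$ exists by Lemma \ref{th:descent}. To achieve freeness, note that $X$ is a perfect $A$-module whose base change $X_K$ is free by Lemma \ref{th:rescale}. It therefore becomes free after inverting one more element of $O$.

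Using $\beta$, we treat homotopy groups as $\bZ/2$-graded. Let $q \in \KU^0(BT)$ be the class of the tautological line bundle. The standard computations for complex oriented theories give the rings from \eqref{eq:rings}:
\begin{equation}
\pi_*(A^{hT}) = R[\beta^{\pm 1}], \qquad \pi_*(A^{tC_p}) = D_p[\beta^{\pm 1}].
\end{equation}
Over $A_K$, homotopy fixed points are computed by the negative cyclic complex \cite{hoyois}, so $\pi_*(X_K^{hT}) = H_K$. We orient $T$ so that the Chern character reads $q = e^u$.

\subsection{A second circle action}
Let $G$ be the cyclic bar construction of the group $\bZ$. We write $\bS[G] = \Sigma^\infty_+G$, so that
\begin{equation} \label{eq:thh-a}
\THH(A) = \THH(\Lambda) \otimes \bS[G].
\end{equation}
As an $E_\infty$-group with $T$-action, $G$ is the free loop space of a circle $U$. It can be replaced by the subgroup of loops $\tau \mapsto a\tau^n$. Thus $G = U \times \bZ$, where $\tau \in T$ acts by $(a,n) \mapsto (a\tau^n,n)$. The augmentation $G \to \bZ$ is the projection.

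The spectrum $M$ is a $T$-equivariant module over $\Lambda \otimes \bS[G]$. Equivalently, it is a $\Lambda$-module with an action of $G \rtimes T$. We have
\begin{equation} \label{eq:orbits}
X = M \otimes_{\bS[G]} \bS[\bZ] = M_{hU}.
\end{equation}
The residual action of $(G \rtimes T)/U = \bZ \times T$ on $X$ consists of multiplication by $s$ and the usual circle action.

Restrict the action on $M$ to $U \times T$, so that $M$ is a local system of $\Lambda$-modules on $BU \times BT$. Every such local system carries a natural action of the endomorphism ring of the unit,
\begin{equation} \label{eq:two-variables}
\Lambda^0(BU \times BT) = O[[z-1,q-1]],
\end{equation}
where $z$ is the tautological line bundle on $BU$. By \eqref{eq:orbits}, this ring acts $T$-equivariantly on $X$, and hence on $H$. Until Section \ref{sec:connections}, the letter $z$ refers to this topologically defined operator.

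\begin{lemma} \label{th:z}
For a suitable orientation of $U$:

(i) Every $a(z,q)$ in \eqref{eq:two-variables} satisfies $a(z,q) \circ s = s \circ a(qz,q)$ on $H$.

(ii) If $a(1,q) = 0$, then $a$ annihilates the image of $\pi_*(M^{hT}) \to H$.

(iii) $z-1$ acts locally nilpotently on $\pi_*X$.

The same holds over $\Lambda_K$, for any $A_K$-linear category, and the operators are natural in that category.
\end{lemma}

\begin{proof}
(i) Conjugation by the generator $s$ of $\bZ \subset G$ acts on $U \times T$ by $c(a,\tau) = (a\tau^{\pm 1},\tau)$. The action of $s$ on $M$ is an equivalence $M \simeq c^*M$ of local systems, and induces multiplication by $s$ on $M_{hU}$. It intertwines the action of a class with that of its pullback by $c$. We have $c^*q = q$ and $c^*z = q^{\pm 1}z$, and the sign is fixed by the orientation of $U$.

(ii) The map $M \to M_{hU}$ is induced by the inclusion of the base point of $BU$. Restriction to that point sets $z = 1$.

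(iii) Every class in $\pi_*(M_{hU})$ comes from a skeleton $\bC P^n \subset BU$, on which $(z-1)^{n+1} = 0$.
\end{proof}

\section{The cyclotomic Frobenius\label{sec:frobenius}}

We now describe $H$ and $z$ at a $p$-th root of unity. Three general results will be used.

\begin{enumerate}
\item[(F1)] $\THH$ is a symmetric monoidal functor from stable categories to cyclotomic spectra. In particular, the Frobenius $\THH \to \THH^{tC_p}$ is a lax symmetric monoidal transformation \cite{ns}, \cite[Section 2]{mathew}.

\item[(F2)] The Frobenius of $\bS[G]$ is induced by the map $G \to G^{hC_p}$ which composes a loop with the $p$-fold cover of the circle \cite[Section IV.3]{ns}.

\item[(F3)] Suppose that $\pi_*A$ is even, and regular noetherian of finite Krull dimension. Then every dualizable $A$-module with $T$-action belongs to the thick subcategory generated by the unit \cite[Section 2]{amn}.
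\end{enumerate}
Our $A$ satisfies the hypothesis of (F3). The map in (F2) is one of $E_\infty$-groups. It multiplies winding numbers by $p$. On constant loops, it is the map $U \to G^{hC_p}$ given by the triviality of the $C_p$-action on $U$.

\subsection{The comparison map}
Compose the Frobenius with the maps from absolute to relative Hochschild homology. This gives a map of $E_\infty$-rings $\phi: \THH(A) \to A^{tC_p}$, and a map of modules
\begin{equation} \label{eq:cartier}
\THH(\cC) \otimes_{\THH(A),\phi} A^{tC_p} \longrightarrow X^{tC_p}.
\end{equation}

\begin{lemma} \label{th:cartier}
The map \eqref{eq:cartier} is an equivalence.
\end{lemma}

\begin{proof}
Consider both sides as functors on smooth and proper $A$-linear categories. The left hand side is symmetric monoidal. The Tate construction is exact and lax symmetric monoidal, hence symmetric monoidal on the thick subcategory generated by the unit. By (F3), the right hand side is therefore symmetric monoidal too. By (F1), so is the transformation between them. A symmetric monoidal transformation is invertible on dualizable objects.
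\end{proof}

Write $E = \Lambda^{tC_p}$. This ring is even, with
\begin{equation}
\pi_0E = \big(O[[q-1]]/(1+q+\cdots+q^{p-1})\big)[(q-1)^{-1}].
\end{equation}
The ring in parentheses is $p$-adically complete, and $p$ divides $(q-1)^{p-1}$ in it. So $E$ is a $\bQ$-algebra. This is the reason for using $K$-theory. Let $\phi_\Lambda: \THH(\Lambda) \to E$ be defined in the same way as $\phi$, and let $\phi_0: \Lambda \to E$ be its restriction along $\Lambda \to \THH(\Lambda)$.

\begin{lemma} \label{th:factor}
As a non-equivariant map of $E_\infty$-rings, $\phi_\Lambda$ is homotopic to the augmentation $\THH(\Lambda) \to \Lambda$ followed by $\phi_0$.
\end{lemma}

\begin{proof}
Both maps factor through $\THH(\Lambda) \otimes \bQ$. That is the free commutative algebra over $\Lambda \otimes \bQ$ on the suspension of the cotangent complex. The cotangent complex is free on the even classes $dx_1,\dots,dx_m,d\beta$. An extension of $\phi_0$ is therefore determined up to homotopy by finitely many elements in the odd homotopy groups of $E$, which vanish.
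\end{proof}

Choose such a homotopy. It gives an equivalence of $E$-modules with $G$-action,
\begin{equation} \label{eq:y}
Y := \THH(\cC) \otimes_{\THH(\Lambda),\phi_\Lambda} E \;\simeq\; M \otimes_{\Lambda,\phi_0} E.
\end{equation}
In particular, $Y_{hU} = X \otimes_{\Lambda,\phi_0} E$ is free over $E[s^{\pm 1}]$ on the classes $e_j$. By (F1) and (F2), the Frobenius induces an $E$-linear map $Y \to M^{tC_p}$ which is $U$-equivariant. Here $U$ acts on the target because its action on $M$ commutes with that of $C_p$. Consider the composite
\begin{equation} \label{eq:f}
F: Y_{hU} \longrightarrow (M^{tC_p})_{hU} \longrightarrow (M_{hU})^{tC_p} = X^{tC_p}.
\end{equation}

\begin{lemma} \label{th:basis}
We have $F \circ s = s^p \circ F$, and the classes $F(e_j)$ form a $D_p$-basis of $\pi_*(X^{tC_p})$.
\end{lemma}

\begin{proof}
On the first factor of \eqref{eq:thh-a}, $\phi$ is given by $\phi_\Lambda$. By (F2), on the second factor it is the augmentation $\bS[G] \to \bS[\bZ]$ followed by $s \mapsto s^p$. So $\phi$ factors as
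\begin{equation}
\THH(A) \longrightarrow E[s^{\pm 1}] \xrightarrow{\;s \mapsto s^p\;} A^{tC_p}.
\end{equation}
Base change of $\THH(\cC)$ along the first map gives $Y_{hU}$, and \eqref{eq:cartier} is the linear extension of $F$ along the second. Now apply Lemma \ref{th:cartier}.
\end{proof}

\subsection{Freeness}
To use Lemma \ref{th:basis}, we need to identify its target with a specialization of $H$.

\begin{lemma} \label{th:free}
The $e_j$ lift to classes in $H$. Hence $X$ is $T$-equivariantly a sum of shifts of $A$, the module $H$ is free over $R$, and
\begin{equation} \label{eq:base-change}
H/(q-1)H = \pi_*X, \quad H \otimes_R D_p = \pi_*(X^{tC_p}), \quad H \otimes_R R_K = H_K.
\end{equation}
\end{lemma}

\begin{proof}
By (F3), $X^{hT}$ is a perfect $A^{hT}$-module, whose base changes to $A$ and to $A^{tC_p}$ are $X$ and $X^{tC_p}$. In particular, $H$ is finitely generated over the noetherian domain $R$. Choose a nonzero $f \in R$ such that $H[f^{-1}]$ is free.

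Write $f = (q-1)^m f'$, where $f'$ has nonzero image in $O[s^{\pm 1}]$. Let $c \in O$ be the leading coefficient of that Laurent polynomial, and choose a prime $p$ which is not invertible in $O[c^{-1}]$. Then $f'$ is not nilpotent in $(O/p)[s^{\pm 1}]$. By \eqref{eq:inclusion}, $D_p[f^{-1}] \neq 0$. Base change to this ring and Lemma \ref{th:basis} show that the generic rank of $H$ equals the rank of $\pi_*X$.

Consider the exact sequence
\begin{equation}
0 \longrightarrow H_*/(q-1)H_* \longrightarrow \pi_*X \longrightarrow \ker(q-1 : H_{*-1} \to H_{*-1}) \longrightarrow 0,
\end{equation}
and localize it at the prime ideal $(q-1)$. The first term has dimension at least the generic rank of $H$, so the last term vanishes. Thus the $(q-1)$-Bockstein spectral sequence of $X^{hT}$ degenerates after localization. Before localization, its first nonzero differential would be a nonzero endomorphism of the free $O[s^{\pm 1}]$-module $\pi_*X$, which would remain nonzero after localization. So all differentials vanish. Since $X^{hT}$ is $(q-1)$-complete, the $e_j$ lift. The lifts define an equivariant map from a sum of shifts of $A$ to $X$, which is an equivalence.
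\end{proof}

By Lemma \ref{th:z}(i) and $(q-1)$-adic continuity, $z$ is $\sigma$-semilinear on $H$. By naturality, the operators it induces on the three modules in \eqref{eq:base-change} are those coming from its action on $X$.

\subsection{The curvature}
Modulo $q-1$, the operator $z$ is linear. At a $p$-th root of unity, $z^p$ is linear. The Frobenius relates the two.

\begin{proposition} \label{th:curvature}
Suppose that $(z-1)^k$ has rank $\leq r$ on $\pi_iX$. Then $(z^p-1)^k$ has rank $\leq r$ on $H_i \otimes_R D_p$, for every prime $p$.
\end{proposition}

\begin{proof}
There are two ring maps $\Lambda \to E$, namely the canonical one and $\phi_0$. Denote the corresponding images of $z$ in $E^0(BU)$ by $z$ and $z'$. Each of $z-1$ and $z'-1$ is a coordinate on the formal group of $E$. So
\begin{equation} \label{eq:unit}
z-1 = \epsilon\,(z'-1) \quad \text{for a unit } \epsilon \in E^0(BU).
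\end{equation}
Since $G$ is commutative, $E^0(BU)$ acts on $\pi_i(Y_{hU})$ by $\pi_0E[s^{\pm 1}]$-linear maps. By \eqref{eq:y}, the action of $z'$ is the base change along $\phi_0$ of the action of $z$ on $\pi_iX$. Hence $(z'-1)^k$ has rank $\leq r$. Let $Z(s)$ be the matrix of $z$ on $\pi_i(Y_{hU})$, in the basis $(e_j)$. By \eqref{eq:unit}, $(Z(s)-1)^k$ also has rank $\leq r$.

We claim that $F \circ z = z \circ F$. The first map in \eqref{eq:f} comes from a map of local systems of $E$-modules on $BU$, so it commutes with $E^0(BU)$. The Tate construction is lax symmetric monoidal, hence compatible with the action of $\Lambda^0(BU)$. Therefore, the action of $z$ on the local system $M^{tC_p}$ agrees with the map obtained by applying $(\cdot)^{tC_p}$ to $z: M \to M$. The second map in \eqref{eq:f} is natural in $M$, and the claim follows.

By Lemma \ref{th:basis}, the matrix of $z$ on $H_i \otimes_R D_p$, in the basis $(F(e_j))$, is thus $Z(s^p)$. Its entries are fixed by $\sigma$, because $\sigma$ fixes $\pi_0E$ and $s^p$. Consequently $z^p$ has matrix $Z(s^p)^p$. Finally, $(Z(s^p)^p-1)^k$ is a multiple of $(Z(s^p)-1)^k$.
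\end{proof}

\section{Differentiation operations\label{sec:connections}}

It remains to identify the topological operator $z$ with the exponential of \eqref{eq:ggm}. We work over $K$ throughout. The ring \eqref{eq:two-variables} is then replaced by $K[[\lambda,u]]$, with $z = e^\lambda$. For any $\bZ/2$-graded dg algebra $\cD$ over $K[s^{\pm 1}]$, Lemma \ref{th:z} provides a natural $K[[u]]$-linear operator $\lambda$ on $\HC^-_*(\cD/K[s^{\pm 1}])$. It satisfies $[\lambda,s] = us$, and annihilates the image of
\begin{equation} \label{eq:absolute}
\HC^-_*(\cD/K) \longrightarrow \HC^-_*(\cD/K[s^{\pm 1}]).
\end{equation}
We will show that the Gauss-Manin operator has the same properties, and that they determine it on $H_K$.

\subsection{Pre-connections}
Suppose that, forgetting the differential, $\cD$ is the tensor product of a $K$-algebra with $K[s^{\pm 1}]$. Then $\theta$ acts on $\cD$. It is a pre-connection in the terminology of \cite[Section 4]{seidel}, and its Kaledin cocycle is $\gamma = [\theta,d_{\cD}]$. The Gauss-Manin operator is $u\nabla_\theta = uL_\theta - \iota_\gamma$, which for $\cD = \cA_s$ is \eqref{eq:ggm}. It is $K[[u]]$-linear and satisfies $[u\nabla_\theta,s] = us$.

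\begin{lemma} \label{th:absolute}
The operator $u\nabla_\theta$ annihilates the image of \eqref{eq:absolute}.
\end{lemma}

\begin{proof}
When $\cD$ is regarded as an algebra over $K$, the pre-connection is a normalized Hochschild cochain, whose coboundary is $\gamma$ up to sign. The Cartan homotopy formula \cite{getzler} then says that, on the negative cyclic complex over $K$,
\begin{equation}
uL_\theta - \iota_\gamma = \pm[b+uB,\iota_\theta].
\end{equation}
The projection to the complex over $K[s^{\pm 1}]$ intertwines the left hand side with $u\nabla_\theta$.
\end{proof}

\subsection{Comparison}
The image of \eqref{eq:absolute} may be zero for $\cA_s$. We therefore pass to a derived fibre, where there are enough flat sections.

\begin{proposition} \label{th:comparison}
On $H_K$, we have $\lambda = u\nabla_\theta$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the exterior algebra over $K[s^{\pm 1}]$ on an odd generator $\eta$, with $d\eta = s-1$. This is a resolution of $K$. Its relative Hochschild homology is the polynomial ring $K[y]$, where $y$ is the even class of $1 \otimes \eta$. That chain is also a negative cyclic cycle, and $(b+uB)\eta = (s-1) + u(1 \otimes \eta)$. Hence
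\begin{equation}
Q := \HC^-_*(\mathcal K/K[s^{\pm 1}]) = K[y][[u]], \qquad s = 1-uy.
\end{equation}
The map $R_K \to Q$ is injective. Indeed, it is the Taylor expansion at $s=1$, followed by a substitution which takes distinct monomials $(s-1)^ju^n$ to distinct monomials $\pm y^ju^{j+n}$.

Set $\cD = \cA_s \otimes_{K[s^{\pm 1}]} \mathcal K$ and $H' = \HC^-_*(\cD/K[s^{\pm 1}])$. As a dg algebra over $K[s^{\pm 1}]$, $\cD$ is quasi-isomorphic to $\cA$ with $s$ acting as $1$, hence to $\cA \otimes_K \mathcal K$. By Lemma \ref{th:free}, the Hochschild complex of $\cA_s$ is equivariantly finite free with trivial circle action. Setting $s=1$ gives the same property for $\cA$. The K\"unneth formula for Hochschild complexes therefore yields two descriptions:
\begin{equation} \label{eq:two}
H_K \otimes_{R_K} Q \;\cong\; H' \;\cong\; \HC^-_*(\cA) \otimes_{K[[u]]} Q.
\end{equation}

The difference $\Delta = \lambda - u\nabla_\theta$ on $H'$ commutes with $s$ and with $K[[u]]$. In the second description in \eqref{eq:two}, the classes $v \otimes 1$ make up the image of \eqref{eq:absolute}. They are annihilated by $\Delta$, by Lemmas \ref{th:z}(ii) and \ref{th:absolute}. So are the classes
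\begin{equation}
(1-s)^j(v \otimes 1) = u^j(v \otimes y^j).
\end{equation}
Since $H'$ has no $u$-torsion, $\Delta(v \otimes y^j) = 0$. These classes span a $u$-adically dense subspace, so $\Delta = 0$ on $H'$.

The inclusion $\cA_s \to \cD$ commutes with $\theta$. Hence the induced map $H_K \to H'$ commutes with $u\nabla_\theta$, as well as with $\lambda$. By the first description in \eqref{eq:two} and the freeness of $H_K$, that map is injective. Therefore $\Delta = 0$ on $H_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
Take $O$ and $H$ from Setup \ref{th:setup}. By Lemma \ref{th:free}, $H_K$ is free, its reduction modulo $u$ is $\HH_*(\cA_s)$, and $H$ is the $R$-span of a basis. By Lemma \ref{th:z}(iii), $\lambda$ is nilpotent on that reduction. The action of $K[[\lambda,u]]$ on $H_K$ is therefore given by $u$-adically convergent series. Together with Proposition \ref{th:comparison}, this proves (i), and shows that the topological operator $z = e^\lambda$ equals $\exp(u\nabla_\theta)$. In particular, $\exp(u\nabla_\theta)$ preserves $H$.

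By Lemma \ref{th:rescale}, $z$ acts on $\pi_iX \otimes_O K = \HH_i(\cA)[s^{\pm 1}]$ as $\exp(-s^2\kappa)$. So $(z-1)^k$ is a multiple of $\kappa^k$ there, and has rank $\leq r_{i,k}$. Since $O \subset K$, the same holds on $\pi_iX$. Proposition \ref{th:curvature} now gives (ii).
\end{proof}

\end{document}
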